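\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\NN}{\mathsf N}
\newcommand{\Sph}{\mathbb S^{\NN-1}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\bh}{\mathbf h}
\newcommand{\fC}{\mathsf C}
\newcommand{\fr}{\mathsf f}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rd}{\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\con}[1]{\stackrel{#1}{\longleftrightarrow}}

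\title{Uniqueness, mixing and analyticity\\ for the two-dimensional Heisenberg model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spin $O(\NN)$ model on $\Z^2$ has no phase transition when $\NN\geq3$. At every inverse temperature and in every constant magnetic field, the influence of an arbitrary boundary condition on an arbitrary local observable decays exponentially, the Gibbs measure is unique, and the free energy is real-analytic. This strengthens the recent theorems of OpenAI and of Ding, Huang and Yang, whose bound on the free-boundary two-point function is our starting point, and it answers the question of the latter authors about general boundary conditions. The main new tool is the Lee--Yang theorem for isotropic $\NN$-component ferromagnets on arbitrary graphs, which we establish for all $\NN$; it was previously available for $\NN\leq3$.
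\end{abstract}

\section{Introduction}

Let $\Sph\subset\R^{\NN}$ be the unit sphere and let $\Lambda\subset\Z^2$ be finite. Given an inverse temperature $\beta>0$, a field $h\in\R^\NN$ and a boundary condition $\zeta\in(\Sph)^{\Lambda^c}$, the spin $O(\NN)$ model on $\Lambda$ is the probability measure
\begin{equation}\label{eq:model}
\mu^\zeta_\Lambda(\rd\sigma):=\frac1{Z^\zeta_\Lambda}\exp\Big(\beta\sum_{uv:\,\{u,v\}\cap\Lambda\neq\varnothing}\sigma_u\cdot\sigma_v+\sum_{v\in\Lambda}h\cdot\sigma_v\Big)\rd\sigma .
\end{equation}
Here the first sum is over nearest-neighbor edges, $\sigma=\zeta$ on $\Lambda^c$, and $\rd\sigma$ is the product of uniform probability measures. The Heisenberg model is the case $\NN=3$. Keeping only the edges inside $\Lambda$ gives the free measure $\mu^\fr_\Lambda$. All lattice distances are taken in $|\cdot|_\infty$. We write $B_L:=\{v:|v|_\infty\leq L\}$ for the box around the origin $o$, and
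\[
\psi(\beta,h):=\lim_{L\to\infty}|B_L|^{-1}\log Z^\zeta_{B_L}
\]
for the free energy, which does not depend on $\zeta$. Finally, $\|\mu-\mu'\|_\Delta\in[0,1]$ is the total variation distance between the marginals of $\mu$ and $\mu'$ on $\Delta$.

Our main result is the following.

\begin{theorem}\label{thm:main}
Fix $\NN\geq3$, $\beta>0$ and $h\in\R^\NN$. There exists $c=c(\NN,\beta,h)>0$ such that for all finite $\Delta\subset\Lambda\subset\Z^2$ and all boundary conditions $\zeta,\zeta'$,
\begin{equation}\label{eq:main}
\|\mu^\zeta_\Lambda-\mu^{\zeta'}_\Lambda\|_\Delta\leq c^{-1}|\Delta|\,e^{-c\dist(\Delta,\Lambda^c)}.
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item[(i)] There is exactly one Gibbs measure $\mu$ on $\Z^2$.
\item[(ii)] If $|F|,|F'|\leq1$ are measurable functions of the spins in $\Delta$ and $\Delta'$ respectively, then $|\operatorname{Cov}_\mu(F,F')|\leq c^{-1}|\Delta|e^{-c\dist(\Delta,\Delta')}$.
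\item[(iii)] If $h=0$, then for \emph{every} $\zeta$, all $L\geq1$ and all $u,v\in B_{L/2}$,
\[
\big|\mu^\zeta_{B_L}[\sigma_o]\big|\leq c^{-1}e^{-cL},\qquad \big|\mu^\zeta_{B_L}[\sigma_u\cdot\sigma_v]\big|\leq c^{-1}e^{-c|u-v|_\infty}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk:compare}
Ding, Huang and Yang \cite[Theorem~1.1]{DHY} proved the first bound in (iii) for constant $\zeta$ and the second for the free measure; the free case was also proved by OpenAI \cite{OAI}. The extension to all $\zeta$ was left open in \cite[Remark~1.3]{DHY}, and \cite{OAI} names (i) and (ii) as statements that it does not reach. Two further works come closest to ours. For $\NN=4$, OpenAI \cite{OAI4} showed that the torus measures have a unique limit, with a mass gap for all local observables; other Gibbs measures are not covered by that uniqueness statement. For $\NN\geq4$, Pei \cite{Pei} derived bounds of the type (iii) from the estimates of \cite{OAI4}, by a method that does not apply to $\NN=3$. To our knowledge, \eqref{eq:main} and (i) were not known at all temperatures for any $\NN\geq3$.
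\end{remark}

The second result concerns analyticity and stability. A \emph{$K$-block} is a set $Kx+\{0,\dots,K-1\}^2$ with $x\in\Z^2$, and a set is \emph{$K$-regular} if it is a finite union of $K$-blocks. A \emph{perturbation} is a family $\Phi=(\Phi_e)$ indexed by the edges, where $\Phi_e$ is a continuous complex function of the two spins of $e$. No symmetry or translation invariance is assumed. Put $\|\Phi\|:=\sup_e\|\Phi_e\|_\infty$ and
\[
\cZ_\Lambda(\zeta):=\mu^\zeta_\Lambda\Big[\exp\Big(\sum_{e\cap\Lambda\neq\varnothing}\Phi_e\Big)\Big].
\]
For real $\Phi$, let $\mu^{\zeta,\Phi}_\Lambda$ be the probability measure obtained by tilting $\mu^\zeta_\Lambda$ with this exponential.

\begin{theorem}\label{thm:analytic}
Fix $\NN\geq3$. The free energy $\psi$ is real-analytic on $(0,\infty)\times\R^\NN$. Furthermore, for each $(\beta,h)$ there exist $K\geq1$ and $\delta>0$ such that the following hold whenever $\|\Phi\|\leq\delta$ and $\Lambda$ is $K$-regular.
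\begin{enumerate}
\item[(i)] $\cZ_\Lambda(\zeta)\neq0$ for every $\zeta$.
\item[(ii)] If $\Phi$ is real and $\zeta,\zeta'$ agree outside a $K$-block $Q\subset\Lambda^c$, then for all $\Delta\subset\Lambda$,
\[
\|\mu^{\zeta,\Phi}_\Lambda-\mu^{\zeta',\Phi}_\Lambda\|_\Delta\leq4^{1-\dist(\Delta,Q)/K}.
\]
In particular, the perturbed model has a unique Gibbs measure.
\end{enumerate}
\end{theorem}

Both theorems rest on a statement about complex zeros which has nothing to do with two dimensions. For $w\in\CC^\NN$ write $w=(w^1,w^\perp)$ with $w^\perp\in\CC^{\NN-1}$, and let
\begin{equation}\label{eq:tube}
\cT:=\{w\in\CC^\NN:\Re w^1>|\Im w^\perp|_2\}.
\end{equation}
The dot product is extended to $\CC^\NN$ bilinearly, and $e_1,\dots,e_\NN$ is the standard basis.

\begin{theorem}[Lee--Yang theorem for all $\NN$]\label{thm:LY}
Let $\NN\geq2$, let $(V,E)$ be a finite graph and let $J_{uv}\geq0$. Then
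\[
\int_{(\Sph)^V}\exp\Big(\sum_{uv\in E}J_{uv}\,\sigma_u\cdot\sigma_v+\sum_{v\in V}\bh_v\cdot\sigma_v\Big)\rd\sigma\neq0\qquad\text{for all }\bh\in\cT^V.
\]
In particular, for $\bh_v\equiv se_1$ all zeros in $s$ are purely imaginary.
\end{theorem}

\begin{remark}
We use the free-boundary decay of \cite{OAI,DHY} as an input and do not reprove it. We obtain no sharp rate, whereas \cite{OAI4} determines the order of the $O(4)$ mass as $\beta\to\infty$. We also do not treat the non-integer $\NN$ of \cite{DHY}. Stability of two-point decay under small anisotropies was proved in \cite{Pei}; Theorem~\ref{thm:analytic} allows arbitrary perturbations, observables and boundary conditions. The dependence of $\delta$ on $\beta$ cannot be removed, by the work of Garban and de Montgolfier \cite{GM1}.
\end{remark}

We now describe the proofs, together with the earlier work on which they draw. General background can be found in the lectures of Peled and Spinka \cite{PS}.

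Polyakov \cite{Pol} predicted that for $\NN\geq3$ the planar model is massive at all temperatures, unlike the XY model \cite{FS}. For a long time the general upper bound was the power law of McBryan and Spencer \cite{MS}. Exponential decay of the spin correlation was obtained in \cite{OAI} through non-commuting rotations, and in \cite{DHY} through loop soups. Such decay says little about rotation-invariant observables like $\sigma_u\cdot\sigma_v$. Indeed, van Enter and Shlosman \cite{vES} exhibited $O(\NN)$-invariant nonlinear ferromagnets on $\Z^2$ whose energy density jumps although no symmetry is broken. A proof of uniqueness must therefore use the bilinear form of the interaction. For $\NN\leq4$ one can split the spin into two pieces of dimension at most two and apply Ginibre's inequality \cite{Gin} to each, as in \cite{CC,OAI4}. This is unavailable for larger $\NN$, and frustrated boundary conditions destroy it in any case. The missing second Griffiths inequality is identified as the obstacle to uniqueness in \cite[Remark~4]{GM2}.

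There are thus two difficulties. The first is frustration. Each coordinate of the spin carries an Ising model with its own sign clusters \cite{Wolff,ES,CC}, and the negative part of $\zeta$ reaches the interior only through the negative clusters attached to the boundary. A boundary condition changes probabilities in $B_L$ by a factor $e^{O(L)}$, while it costs $e^{-cL^2}$ for these clusters to have macroscopic mass. Hence some concentric square carries negative boundary clusters of mass at most $\eta L$. Inside that square the measure is within a factor $e^{O(\eta L)}$ of a ferromagnetic one, for which the random walk representation of Brydges, Fr\"ohlich and Spencer \cite{BFS} gives decay at a rate independent of $\eta$. This is done in Section~\ref{sec:clusters}. The choice of the square is in the spirit of the minimal section argument for Wulff shapes \cite{BIV}.

The second difficulty is to pass from signs to all observables, and here Theorem~\ref{thm:LY} replaces correlation inequalities. Put fields $se_1$ and $te_1$ on the two sides of an annulus, and let $f(s,t)$ be the partition function. If sign clusters rarely cross, then $f(-s,t)\approx f(s,t)$. We show that a function with the Lee--Yang property can be nearly even in one variable only if it is nearly a product (Lemma~\ref{lem:schwarz}). Letting $s$ and $t$ grow until both sides are pinned then decouples the inside of the annulus from the outside; see Section~\ref{sec:mixing}. For the plane rotator, Dunlop \cite{Dun} had earlier connected zero-free regions with bounds on general truncated correlations by the two-point function.

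The theorem of Lee and Yang \cite{LY} was extended to $\NN=2,3$ by way of quantum spins \cite{SF,DN}. Lieb and Sokal \cite{LS} treated $\NN=2$ directly, and $\NN\geq3$ for sufficiently anisotropic couplings; see \cite{Koz} for recent partial results in the isotropic case. From \cite{LS} we take the region \eqref{eq:tube} and the view of the interaction as a differential operator acting on zero-free functions. Our addition is Proposition~\ref{prop:heat}: the heat flow preserves the class of polynomials with no zero in $\cT$. Its one-variable case is classical (see \cite{dB}).

Finally, Section~\ref{sec:analytic} deduces Theorem~\ref{thm:analytic} from Theorem~\ref{thm:main} along known lines. That weak mixing implies strong mixing in the plane is due to Martinelli, Olivieri and Schonmann \cite{MOS} (see also \cite{Ott}), and the passage to analyticity goes back to Dobrushin and Shlosman \cite{DS}. We give short proofs in the form needed for continuous spins.

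\paragraph{Statement:} This manuscript was written by an AI system and has not been refereed. The only recent result used in the proofs is Theorem~\ref{thm:input}. Its two sources are preprints, and OpenAI reports a Lean formalization of it. Theorem~\ref{thm:LY} does not depend on it.

\section{Preliminaries}

Except in Section~\ref{sec:LY}, we fix $\NN\geq3$, $\beta>0$ and $h$. By a rotation we assume that
\[
h=|h|_2\,e_\NN,
\]
so that all coordinates $h^i$ are nonnegative and $h^1=0$. Large constants are denoted by $C$ and small ones by $c$. They depend only on $(\NN,\beta,h)$ unless indicated, and those without a subscript may change between occurrences. We write $S_L:=\{v:|v|_\infty=L\}$, $\partial_{v,i}:=\partial/\partial\sigma^i_v$ and $\nabla_v:=(\partial_{v,i})_{i\leq\NN}$.

We often use \emph{finite energy}: given all other spins, the spins in a set $D$ have a density between $e^{-C|D|}$ and $e^{C|D|}$. This remains true after tilting by a weight $W$ with $|\nabla_v\log W|_2\leq4\beta$ for all $v$, or by a real perturbation with $\|\Phi\|\leq1$.

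\subsection{Decay under the free boundary condition}

\begin{theorem}[{\cite[Theorem~1.1]{OAI}}]\label{thm:input}
There exist $C_0,c_0>0$ depending only on $\NN\geq3$ and $\beta$ with the following property. For every finite subgraph of $\Z^2$ and all couplings $J_{uv}\in[0,\beta]$, the probability measure proportional to $\exp(\sum_{uv}J_{uv}\sigma_u\cdot\sigma_v)\rd\sigma$ satisfies, for all vertices $x,y$,
\[
0\leq\langle\sigma_x\cdot\sigma_y\rangle\leq G(x-y),\qquad G(x):=C_0e^{-c_0|x|_\infty}.
\]
\end{theorem}

We only need couplings of the form $\beta r_ur_v$ with $r_v\in[0,1]$. This case is also given by \cite[Theorem~1.1 and Remark~1.2]{DHY}.

\subsection{Sign clusters}\label{subsec:ES}

Given the spins, independently for each edge $e=uv$ of the model and each \emph{color} $i\leq\NN$, declare $e$ to be $i$-open ($\omega^i_e=1$) with probability $1-\exp(-2\beta(\sigma^i_u\sigma^i_v)_+)$. We keep the same symbol for the joint law of $(\sigma,\omega)$, and write $\con{i}$ for connection by $i$-open edges. In the joint density, the factor $\exp(\beta\sigma^i_u\sigma^i_v)$ is replaced by
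\begin{equation}\label{eq:ES}
e^{-\beta|\sigma^i_u\sigma^i_v|}\,\ind_{\omega^i_e=0}+2\sinh(\beta|\sigma^i_u\sigma^i_v|)\,\ind_{\omega^i_e=1}\ind_{\sigma^i_u\sigma^i_v>0}.
\end{equation}
This expression involves the signs only through the requirement that they agree along open edges. Under $\rd\sigma$, the signs of all coordinates are fair, independent, and independent of the absolute values. Therefore, if we reveal $|\sigma^i|$ on some vertices and $\omega^i$ on some edges between them, each revealed cluster carries a single sign, and these signs are weighted only by the field and by the unrevealed edges. The \emph{mass} of a cluster $\fC$ of color $i$ is $m_\fC:=\sum_{u\in\fC}|\sigma^i_u|$.

\subsection{A Gaussian inequality}

The next lemma is the Gaussian inequality of \cite{BFS}, with the uniformity in Theorem~\ref{thm:input} taking the place of monotonicity in the couplings. Let $\langle\cdot\rangle_0$ denote the free measure on a finite set $\Lambda$ in zero field.

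\begin{lemma}\label{lem:gauss}
If $F$ is an entire function on $(\CC^\NN)^\Lambda$ with nonnegative Taylor coefficients, then for all $x\in\Lambda$ and $i\leq\NN$,
\[
\langle\sigma^i_xF\rangle_0\leq\sum_{y\in\Lambda}G(x-y)\,\langle\partial_{y,i}F\rangle_0 .
\]
\end{lemma}

\begin{proof}
It suffices to treat a monomial $F$. For $\ell\in(0,\infty)^\Lambda$ put $\phi_v=\sqrt{2\ell_v}\,\sigma_v$, and for a polynomial $P$ define
\[
p_P(\ell):=\prod_{v\in\Lambda}\ell_v^{\NN/2-1}\int P(\phi)\exp\Big(\beta\sum_{uv\subset\Lambda}\phi_u\cdot\phi_v\Big)\rd\sigma .
\]
Extended by zero, $p_P$ is continuous on $\R^\Lambda$ because $\NN\geq3$. Let $J$ be $\beta$ times the adjacency matrix of $\Lambda$, and view $\lambda\in(4\beta,\infty)^\Lambda$ as a diagonal matrix. In polar coordinates, the Laplace transform $\hat p_P(\lambda)=\int e^{-\lambda\cdot\ell}p_P(\ell)\rd\ell$ is a fixed constant times
\[
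\int_{(\R^\NN)^\Lambda}P(\phi)\exp\Big(-\frac12\sum_{j\leq\NN}\phi^j\cdot(\lambda-J)\phi^j\Big)\rd\phi .
\]
Gaussian integration by parts gives $\hat p_{\phi^i_xP}=\sum_y(\lambda-J)^{-1}_{xy}\,\hat p_{\partial_{y,i}P}$. Moreover,
\[
(\lambda-J)^{-1}_{xy}=\sum_{n\geq0}\ \sum_{x=v_0\sim\dots\sim v_n=y}\beta^n\prod_{k=0}^n\lambda_{v_k}^{-1},
\]
where the paths stay in $\Lambda$, and $\lambda_v^{-1}$ is the Laplace transform of Lebesgue measure on the $v$-th half-axis. Hence $(\lambda-J)^{-1}_{xy}$ is the Laplace transform of a positive, locally finite measure $w_{xy}$ on $[0,\infty)^\Lambda$. By uniqueness of Laplace transforms and continuity,
\begin{equation}\label{eq:conv}
p_{\phi^i_xP}=\sum_yw_{xy}*p_{\partial_{y,i}P}\qquad\text{everywhere on }\R^\Lambda.
\end{equation}

We draw two conclusions. First, by induction on the degree, if $P$ has nonnegative coefficients then $p_P=\nu_P*p_1$ for a positive, locally finite measure $\nu_P$ on $[0,\infty)^\Lambda$. Second, $w_{xy}*p_1=p_{\phi^i_x\phi^i_y}$. When $\ell\in(0,\frac12]^\Lambda$, the couplings $2\beta\sqrt{\ell_u\ell_v}$ are at most $\beta$, so Theorem~\ref{thm:input} yields
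\[
(w_{xy}*p_1)(\ell)\leq G(x-y)\,p_1(\ell)\qquad\text{for all }\ell\in(-\infty,\tfrac12]^\Lambda .
\]
Convolve this with $\nu_{\partial_{y,i}F}$, sum over $y$, and evaluate at $\ell\equiv\frac12$. By \eqref{eq:conv}, division by $p_1$ at that point gives the claim.
\end{proof}

\section{A Lee--Yang theorem for the spin \texorpdfstring{$O(\NN)$}{O(N)} model}\label{sec:LY}

In this section $\NN\geq2$. We prove the following extension of Theorem~\ref{thm:LY}, in which the extra factors will later arise from summing over cluster signs.

\begin{theorem}\label{thm:LY2}
In the setting of Theorem~\ref{thm:LY}, let $a_1,\dots,a_k\in[0,\infty)^V$ with $k\geq0$, and put
\[
Z(\bh):=\int\exp\Big(\sum_{uv\in E}J_{uv}\,\sigma_u\cdot\sigma_v+\sum_v\bh_v\cdot\sigma_v\Big)\prod_{j=1}^k\cosh\Big(\sum_va_{j,v}\sigma^1_v\Big)\rd\sigma .
\]
Then $Z$ has no zero in $\cT^V$. In addition, for $\bh\in\overline{\cT}^V$, $a\in[0,\infty)^V$ and $\Re s\geq0$,
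\begin{equation}\label{eq:reflect}
|Z(\bh-\bar s\,ae_1)|\leq|Z(\bh+s\,ae_1)|,
\end{equation}
where $ae_1$ stands for the field $(a_ve_1)_{v\in V}$ and $\overline{\cT}$ is the closure of $\cT$.
\end{theorem}

The substitution $w=(z_1,\mathrm iz_2,\dots,\mathrm iz_\NN)$ reveals a Lorentz symmetry. It turns $w\cdot w$, the Laplacian and $\cT$ into
\[
[z,z]:=z_1^2-\sum_{j\geq2}z_j^2,\qquad\Box:=\partial_1^2-\sum_{j\geq2}\partial_j^2,\qquad T:=\Omega+\mathrm i\R^\NN,
\]
where $\Omega:=\{x\in\R^\NN:x_1>0,\ [x,x]>0\}$ is the forward light cone. For a polynomial $q$ we write $q_t:=e^{t\Box}q$; the exponential series terminates.

\begin{proposition}\label{prop:heat}
If a polynomial $q$ has no zero in $T$, then neither does $q_t$, for any $t\geq0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:LY2} assuming Proposition~\ref{prop:heat}]
Call a polynomial $P$ on $(\CC^\NN)^V$ \emph{stable} if it has no zero in $\cT^V$. If $P$ is stable, $\bh\in\cT^V$ and $a\in[0,\infty)^V$, then every root $r$ of $s\mapsto P(\bh+sae_1)$ has $\Re r<0$. Thus $|-\bar s-r|<|s-r|$ when $\Re s>0$, and so
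\begin{equation}\label{eq:reflectP}
|P(\bh-\bar sae_1)|\leq|P(\bh+sae_1)|\qquad(\Re s>0),
\end{equation}
with strict inequality unless the polynomial in $s$ is a nonzero constant. We claim that two averaging operations preserve stability.

The first is $P\mapsto\frac12[P(\cdot+ae_1)+P(\cdot-ae_1)]$. Here the claim follows from \eqref{eq:reflectP} at $s=1$ and the description of the equality case.

The second is $P\mapsto\E P(\cdot+\sqrt J\,\ind_e\xi)$, where $J\geq0$, $\xi$ is a standard Gaussian vector in $\R^\NN$, and $\ind_e\xi$ is the field equal to $\xi$ at both ends of the edge $e$ and to zero elsewhere. Fix $\bh\in\cT^V$ and choose $\eta>0$ with $\bh_v-\eta e_1\in\cT$ for all $v$. Since $\cT+\cT\subset\cT$, the polynomial $w\mapsto P(\bh+\ind_e(w-\eta e_1))$ has no zero in $\cT$. Our average is the value at $\eta e_1\in\cT$ of this polynomial after applying $\exp(\frac J2\sum_j\partial_{w^j}^2)$. It is nonzero by Proposition~\ref{prop:heat}.

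We next consider a single spin. If $j_1<j_2<\cdots$ are the positive zeros of the Bessel function of order $\NN/2-1$, then by \cite[\S\S15.25, 15.41]{Wat},
\[
\Theta(w):=\int_{\Sph}e^{w\cdot\sigma}\rd\sigma=\sum_{l\geq0}\frac{\Gamma(\NN/2)\,(w\cdot w/4)^l}{l!\,\Gamma(l+\NN/2)}=\prod_{l\geq1}\Big(1+\frac{w\cdot w}{j_l^2}\Big).
\]
No factor vanishes in $\cT$. Indeed, if $z=x+\mathrm iy\in T$ and $[z,z]$ is real, then $y$ is Lorentz-orthogonal to $x\in\Omega$, so $[y,y]\leq0$ and $[z,z]=[x,x]-[y,y]>0$. The partial products $\Theta_n$ satisfy $|\Theta_n(w)|\leq\Theta(|w|_2e_1)\leq e^{|w|_2}$.

Now take independent standard Gaussian vectors $(\xi_e)_{e\in E}$ and fair signs $(\varepsilon_j)_{j\leq k}$, and set
\[
\Xi_v:=\sum_{e\ni v}\sqrt{J_e}\,\xi_e+\sum_j\varepsilon_ja_{j,v}e_1,\qquad P_n(\bh):=\E\prod_v\Theta_n(\bh_v+\Xi_v).
\]
The polynomial $P_n$ is obtained from the stable polynomial $\prod_v\Theta_n(\bh_v)$ by finitely many of the two operations, so it is stable. For unit vectors $\sigma_u,\sigma_v$ we have $\E\exp(\sqrt J\,\xi\cdot(\sigma_u+\sigma_v))=e^Je^{J\sigma_u\cdot\sigma_v}$. By dominated convergence, $P_n\to e^{\sum_eJ_e}Z$ locally uniformly. Since $Z>0$ at real fields, Hurwitz's theorem shows that $Z$ has no zero in $\cT^V$. Finally, \eqref{eq:reflect} follows from \eqref{eq:reflectP} by taking limits.
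\end{proof}

\subsection{Heat flow and the light cone}

The idea is to examine the earliest possible appearance of a zero, over all polynomials of a given degree at once. At that moment the zero set must be advancing into $T$, whereas the equation $\partial_tq_t=\Box q_t$ forbids this.

\begin{proof}[Proof of Proposition~\ref{prop:heat}]
Let $\mathcal S_n$ be the set of polynomials of degree at most $n$ with no zero in $T$. For $q\in\mathcal S_n$ and $z\in T$, the roots $r$ of $s\mapsto q(z+se_1)$ have negative real part. Summing $-1/r$ over them gives
\begin{equation}\label{eq:herglotz}
\Re\frac{\partial_1q}{q}\geq0\qquad\text{on }T.
\end{equation}
By the open mapping theorem, $\partial_1q$ either has no zero in $T$ or vanishes identically. In the second case $q$ has no zero in $\CC^\NN$, since any point can be moved into $T$ by changing $z_1$, and so $q$ is constant. Thus
\begin{equation}\label{eq:lucas}
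q\in\mathcal S_n\text{ nonconstant}\quad\Longrightarrow\quad\partial_1q\in\mathcal S_{n-1}.
\end{equation}
We prove by induction on $n$ that $e^{t\Box}\mathcal S_n\subset\mathcal S_n$ for all $t\geq0$. The case $n=0$ is trivial. Suppose that the claim holds for $n-1$ but fails for $n$.

\textsf{Step 1: an extremal polynomial.}
Suppose that $q\in\mathcal S_n$, $t\geq0$ and $q_t(x+\mathrm iy)=0$ with $x\in\Omega$. Let $M$ be $[x,x]^{1/2}$ times a Lorentz transformation preserving $\Omega$, chosen so that $Me_1=x$. Then $\tilde q(z):=q(Mz+\mathrm iy)$ belongs to $\mathcal S_n$, and $\tilde q_s(z)=q_{s[x,x]}(Mz+\mathrm iy)$. In particular $\tilde q_{t/[x,x]}(e_1)=0$. Consequently
\[
\tau:=\inf\{s\geq0:\ q_s(e_1)=0\text{ for some }q\in\mathcal S_n\}
\]
is finite, and for all $q\in\mathcal S_n$, $t\geq0$ and $x+\mathrm iy\in T$,
\begin{equation}\label{eq:barrier}
q_t(x+\mathrm iy)=0\quad\Longrightarrow\quad t\geq\tau\,[x,x].
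\end{equation}
The polynomials in $\mathcal S_n$ whose coefficient vector has norm one form a compact set, by Hurwitz's theorem. The infimum is therefore attained: we fix $q\in\mathcal S_n$ with $q_\tau(e_1)=0$. Since $q(e_1)\neq0$, we have $\tau>0$ and $q$ is nonconstant.

\textsf{Step 2: the shape of the zero set.}
By \eqref{eq:lucas} and the induction hypothesis, $\partial_1q_\tau=(\partial_1q)_\tau\in\mathcal S_{n-1}$. Applying \eqref{eq:herglotz} to it, we get
\begin{equation}\label{eq:sign1}
\partial_1q_\tau(e_1)\neq0,\qquad\Re\frac{\partial_1^2q_\tau(e_1)}{\partial_1q_\tau(e_1)}\geq0 .
\end{equation}
Write $z'=(z_2,\dots,z_\NN)$. The implicit function theorem provides a holomorphic function $g(z',t)$ near $(0,\tau)$ with $g(0,\tau)=1$ and
\begin{equation}\label{eq:implicit}
q_t\big(g(z',t),z'\big)=0 .
\end{equation}
For small complex $z'$ and real $t$ on either side of $\tau$, the point $(g,z')$ lies in $T$, so \eqref{eq:barrier} gives
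\[
\big(\Re g(z',t)\big)^2\leq t/\tau+|\Re z'|_2^2,
\]
with equality at $(0,\tau)$. The first derivatives of the two sides in $t$, $\Re z_j$ and $\Im z_j$ must agree there. Also, $y\mapsto\Re g(\mathrm iye_j,\tau)$ has a local maximum at $y=0$. Hence, at $(0,\tau)$ and for every $j\geq2$,
\begin{equation}\label{eq:sign2}
\Re\partial_tg=\frac1{2\tau},\qquad\partial_jg=0,\qquad\Re\partial_j^2g\geq0 .
\end{equation}

\textsf{Step 3: the contradiction.}
Differentiate \eqref{eq:implicit} twice in $z_j$, or once in $t$, and use $\partial_jg=0$. At our point this gives $\partial_j^2q_\tau=-\partial_1q_\tau\,\partial_j^2g$ and $\Box q_\tau=-\partial_1q_\tau\,\partial_tg$. Therefore
\[
\frac{\partial_1^2q_\tau(e_1)}{\partial_1q_\tau(e_1)}+\sum_{j\geq2}\partial_j^2g+\partial_tg=0 .
\]
By \eqref{eq:sign1} and \eqref{eq:sign2}, the left-hand side has real part at least $1/(2\tau)>0$, which is absurd.
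\end{proof}

\subsection{Nearly even functions nearly factorize}

The following lemma is the form in which zero-freeness will be used. Let $\HH:=\{s\in\CC:\Re s>0\}$.

\begin{lemma}\label{lem:schwarz}
Let $f$ be entire on $\CC^2$ and positive on $\R^2$, with $f(-s,-t)=f(s,t)$. Suppose that on $\HH^2$ we have $f\neq0$ and $|f(-\bar s,t)|\leq|f(s,t)|$. If $s_0,t_0>0$ and $0\leq\epsilon\leq\frac1{18}$ satisfy $f(-s_0,t_0)\geq(1-\epsilon)f(s_0,t_0)$, then
\[
|\partial_s\partial_t\log f(s_0,t_0)|\leq\frac{144\,\epsilon}{s_0t_0}.
\]
\end{lemma}

\begin{proof}
If $b$ is holomorphic on $\HH$ with $|b|\leq1$ and $r>0$, then
\begin{equation}\label{eq:harnack}
1-|b(z)|\leq3(1-|b(r)|)\qquad\text{for }|z-r|\leq r/2.
\end{equation}
To see this, rotate $b$ so that $b(r)\geq0$ and apply Harnack's inequality to $1-\Re b$ in the disc $|z-r|<r$.

Since $f$ is even and real on $\R^2$,
\[
\rho(s,t):=\Big|\frac{f(-\bar s,t)}{f(s,t)}\Big|=\Big|\frac{f(s,-\bar t)}{f(s,t)}\Big|\leq1\qquad\text{on }\HH^2.
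\]
So $\rho$ is the modulus of a holomorphic function in each variable separately. Two applications of \eqref{eq:harnack} give $\rho\geq1-9\epsilon\geq\frac12$ on the bidisc $D:=\{|s-s_0|\leq s_0/2,\ |t-t_0|\leq t_0/2\}$. As $D$ is invariant under $s\mapsto\bar s$, both $f(s,t)$ and $f(-s,t)$ have holomorphic logarithms near $D$. Call them $g$ and $\tilde g$. Then
\[
0\leq-\log\rho(s,t)=\Re g(s,t)-\Re\tilde g(\bar s,t)\leq18\epsilon\qquad\text{on }D.
\]
Put $s=s_0+\frac{s_0}2e^{\mathrm i\alpha}$ and $t=t_0+\frac{t_0}2e^{\mathrm i\alpha'}$, and take the Fourier coefficient of index $(1,1)$ in $(\alpha,\alpha')$. The term $\Re g$ contributes $\frac{s_0t_0}8\partial_s\partial_tg(s_0,t_0)$. The term $\Re\tilde g(\bar s,t)$ contains only the indices $\pm(-k,l)$ with $k,l\geq0$, and contributes nothing. The coefficient is at most $18\epsilon$ in modulus, which proves the lemma.
\end{proof}

\section{Exponential decay of sign clusters}\label{sec:clusters}

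In this section we show that no boundary condition can make the clusters of color $1$ long.

\begin{theorem}\label{thm:arm}
For all $L\geq1$ and all $\zeta$, we have $\mu^\zeta_{B_L}(o\con{1}S_L)\leq Ce^{-cL}$.
\end{theorem}

The proof combines two estimates. The first concerns the negative clusters that reach the boundary. With connections taken inside $B_L$, define
\[
M^i:=\sum_{u\in B_L}|\sigma^i_u|\,\ind\{\sigma^i_u<0,\ u\con{i}S_L\}.
\]

\begin{lemma}\label{lem:mass}
For every $\eta>0$ there exists $c_\eta>0$ such that $\mu^\zeta_{B_L}(M^i\geq\eta L^2)\leq c_\eta^{-1}e^{-c_\eta L^2}$ for all $L\geq1$, $\zeta$ and $i$.
\end{lemma}

The second concerns boundary weights without frustration.

\begin{lemma}\label{lem:ferro}
Let $k\geq1$ and let $W$ be an entire function of $(\sigma_v)_{v\in S_k}$ with nonnegative Taylor coefficients. Suppose that $W>0$ and $|\nabla_v\log W|_2\leq4\beta$ for real arguments. Then the probability measure $\nu\propto W\mu^\fr_{B_k}$ satisfies $\nu(o\con{1}S_k)\leq C_1e^{-c_1k}$, with constants independent of $k$ and $W$.
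\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:arm} assuming Lemmas~\ref{lem:mass} and~\ref{lem:ferro}]
Assume $L\geq2$ and let $L/2\leq k<L$. Let $\mathcal F_k$ be generated, for all colors $i$, by $|\sigma^i_u|$ for $u\in B_L\setminus B_k$ and by $\omega^i_e$ for the edges that meet $B_L$ but not $B_k$. The revealed open edges define \emph{outer clusters} of each color. If an outer cluster joins $B_L$ to $B_L^c$, its sign is dictated by $\zeta$, and we call it \emph{positive} or \emph{negative} accordingly. Outer clusters contained in $B_L\setminus B_k$ are called \emph{free}. For an outer cluster $\fC$ of color $i=i(\fC)$, put
\[
a_\fC(\sigma):=\beta\sum_{u\in\fC,\ v\in S_k,\ u\sim v}|\sigma^i_u|\,\sigma^i_v .
\]
Given $\mathcal F_k$, this is a linear function of the spins on $S_k$ with nonnegative coefficients. We sum over the signs of the free clusters as in Section~\ref{subsec:ES}. The conditional law on $B_k$ given $\mathcal F_k$ is then proportional to $We^{-R}\mu^\fr_{B_k}$, where
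\[
W:=\prod_{\fC\text{ free}}\cosh\big(h^{i(\fC)}m_\fC+a_\fC\big)\prod_{\fC\text{ positive}}e^{a_\fC},\qquad R:=\sum_{\fC\text{ negative}}a_\fC .
\]
The function $W$ has nonnegative Taylor coefficients. It is also a positive combination of functions $\exp(\sum_vb_v\cdot\sigma_v)$ with $|b_v|_2\leq4\beta$, so Lemma~\ref{lem:ferro} applies to it. A vertex of $S_{k+1}$ has at most one neighbor in $B_k$. Hence $|R|\leq\beta Y_k$, where
\[
Y_k:=\sum_{\fC\text{ negative}}\ \sum_{u\in\fC\cap S_{k+1}}|\sigma^{i(\fC)}_u|
\]
is $\mathcal F_k$-measurable. Take $\eta:=c_1/(8\beta)$. On the event $\{Y_k\leq\eta L\}$ we obtain
\begin{equation}\label{eq:goodlayer}
\mu^\zeta_{B_L}(o\con{1}S_k\mid\mathcal F_k)\leq e^{2\beta\eta L}C_1e^{-c_1k}\leq C_1e^{-c_1L/4}.
\end{equation}
On the other hand $\sum_kY_k\leq\sum_iM^i$, and there are at least $L/3$ values of $k$. If $Y_k>\eta L$ for all of them, then $M^i\geq\eta L^2/(3\NN)$ for some $i$. By Lemma~\ref{lem:mass} and a union bound over $k$ in \eqref{eq:goodlayer},
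\[
\mu^\zeta_{B_L}(o\con{1}S_L)\leq Ce^{-cL^2}+C_1Le^{-c_1L/4}.\qedhere
\]
\end{proof}

\subsection{The mass of the negative clusters}

\begin{proof}[Proof of Lemma~\ref{lem:mass}]
The law of the spins and edges inside $B_L$ under $\mu^\zeta_{B_L}$ has density at most $e^{CL}$ with respect to $\mu^\fr_{B_L}$. It therefore suffices to prove the bound for $\mu^\fr_{B_L}$. Condition on $\omega^i$ and on all coordinates other than the $i$-th. The clusters of color $i$ then have independent signs, with weights $e^{\pm h^im_\fC}$. At most $8L$ of them meet $S_L$.

If $h^i>0$, each cluster meeting $S_L$ contributes at most a factor $2$ to the conditional expectation of $e^{2h^iM^i}$. Thus $\mu^\fr_{B_L}[e^{2h^iM^i}]\leq2^{8L}$, and Markov's inequality concludes.

Suppose that $h^i=0$, and let $\Sigma:=\sum_{v\in B_L}\sigma^i_v$ and $t\geq0$. The conditional expectation of $e^{t\Sigma}$ equals $\prod_\fC\cosh(tm_\fC)$. This is at least $2^{-8L}e^{tM^i}$, since $M^i$ is at most the total mass of the clusters meeting $S_L$. Next, apply Lemma~\ref{lem:gauss} to $F=\exp(t\Sigma+\sum_vh\cdot\sigma_v)$, for which $\partial_{y,i}F=tF$. With $\chi:=\sum_{x\in\Z^2}G(x)$, we find
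\[
\frac{\rd}{\rd t}\log\mu^\fr_{B_L}[e^{t\Sigma}]\leq\chi t|B_L|\leq9\chi tL^2 .
\]
Hence $\mu^\fr_{B_L}[e^{tM^i}]\leq2^{8L}\exp(\frac92\chi t^2L^2)$. The choice $t=\eta/(9\chi)$ gives
\[
\mu^\fr_{B_L}(M^i\geq\eta L^2)\leq2^{8L}\exp\big(-\eta^2L^2/(18\chi)\big).\qedhere
\]
\end{proof}

\subsection{Ferromagnetic boundary weights}

\begin{proof}[Proof of Lemma~\ref{lem:ferro}]
Let $F:=W\exp(\sum_vh\cdot\sigma_v)$, so that $\nu[\,\cdot\,]=\langle\,\cdot\,F\rangle_0/\langle F\rangle_0$. Fix $y\in S_k$. Since $h^1=0$, Lemma~\ref{lem:gauss} applied to $\sigma^1_yF$ gives
\[
\nu[\sigma^1_o\sigma^1_y]\leq G(y)+4\beta\sum_{z\in S_k}G(z)\leq Cke^{-c_0k}.
\]
Under $\langle\cdot\rangle_0$, given the absolute values and the edges of all colors, the cluster signs are fair and independent, and $F$ is a polynomial in them with nonnegative coefficients. The conditional expectation of $\sigma^1_o\sigma^1_yF$ is therefore nonnegative. On $\{o\con{1}y\}$ we also have $\sigma^1_o\sigma^1_y=|\sigma^1_o\sigma^1_y|$. It follows that
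\[
\nu\big[|\sigma^1_o\sigma^1_y|\,\ind\{o\con{1}y\}\big]\leq\nu[\sigma^1_o\sigma^1_y].
\]
By finite energy, $\nu(|\sigma^1_v|\leq r)\leq Cr$ for every $v$ and $r>0$. Thus $\nu(o\con{1}y)\leq Cr+Cr^{-2}ke^{-c_0k}$. Take $r=e^{-c_0k/3}$ and sum over $y\in S_k$.
\end{proof}

\section{Mixing via the Lee--Yang theorem}\label{sec:mixing}

In this section we prove Theorem~\ref{thm:main}. Fix a finite nonempty set $\Delta$ and an integer $m\geq2$. With $d(v):=\dist(v,\Delta)$, we divide $\Lambda:=\{d\leq5m\}$ into the three regions
\[
I:=\{d\leq m\},\qquad U:=\{m<d\leq4m\},\qquad O:=\{4m<d\leq5m\}.
\]
The two sides of $U$ are $A:=\{d=m+1\}$ and $A':=\{d=4m\}$. By Theorem~\ref{thm:arm}, there are $C_2\geq1$ and $c_2>0$ such that
\begin{equation}\label{eq:theta}
\sup_\zeta\mu^\zeta_{B_{m-1}}(o\con{1}S_{m-1})\leq\theta:=C_2e^{-c_2m}.
\end{equation}
We set $\epsilon:=|\Lambda|\theta$, so that $\epsilon\leq C|\Delta|m^2e^{-c_2m}$. Only edges and clusters of color $1$ appear below.

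\begin{definition}
An \emph{admissible weight} on $A$ is a function of the form
\[
W(\sigma)=\exp\Big(\sum_{v\in A}b_v\cdot\sigma_v\Big)\prod_{j=1}^k\cosh\Big(\sum_{v\in A}a_{j,v}\sigma^1_v\Big),\qquad b_v\in\R^\NN,\quad b^1_v=0,\quad a_{j,v}\geq0,
\]
such that $|\nabla_v\log W|_2\leq4\beta$ on $(\R^\NN)^A$ for all $v$. Admissible weights on $A'$ are defined likewise.
\end{definition}

The key statement is that two such weights barely interact across $U$.

\begin{proposition}\label{prop:factor}
Suppose that $\epsilon\leq\frac1{18}$. There are real functionals $\kappa,\kappa'$ such that for all admissible weights $W$ on $A$ and $W'$ on $A'$,
\[
\big|\log\mu^\fr_U[WW']-\kappa(W)-\kappa'(W')\big|\leq Cm^2\epsilon .
\]
\end{proposition}

The functionals are given explicitly in \eqref{eq:kappa}, which makes their measurability clear.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:factor}]
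By the Markov property, the marginal on $\Delta$ in any domain containing $\{d\leq5m\}$ is a mixture of marginals for $\Lambda=\{d\leq5m\}$. For \eqref{eq:main} it thus suffices to prove, for this $\Lambda$, that
\begin{equation}\label{eq:goal}
\|\mu^\zeta_\Lambda-\mu^{\zeta'}_\Lambda\|_\Delta\leq Cm^2\epsilon .
\end{equation}
We may assume that $m^2\epsilon\leq\frac1{18}$, since otherwise \eqref{eq:goal} is trivial.

Let $X$ record $\sigma^\perp$ on $I$, $\sigma^1$ on $\Delta$, and $\omega^1$ on the edges inside $I$. Let $Y$ record $\sigma^\perp$ on $O$, and $\omega^1$ on the edges that meet $O$ but not $U$. Note that $\sigma^\perp_v$ determines $|\sigma^1_v|$, and that $X$ determines the spins on $\Delta$. Call $X$ \emph{good} if its open edges do not join $\Delta$ to $\{d=m\}$. Call $Y$ \emph{good} if its open edges do not join $\{d=4m+1\}$ to $\Lambda^c$. If either is not good, then some $x$ with $x+B_{m-1}\subset\Lambda$ is connected to $x+S_{m-1}$. By \eqref{eq:theta} and the Markov property,
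\begin{equation}\label{eq:good}
\mu^\zeta_\Lambda(X\text{ and }Y\text{ are good})\geq1-\epsilon .
\end{equation}

Let $\pi:=\mu^\fr_I$. Let $\pi^\zeta$ be the model on $O$ with boundary condition $\zeta$ on $\Lambda^c$ and with the edges to $U$ deleted. Define functions of the spins on $A$ and on $A'$, respectively, by
\[
W_X:=\pi\Big[\exp\Big(\beta\sum_{\substack{u\in I,\,v\in A\\u\sim v}}\sigma_u\cdot\sigma_v\Big)\Bigm|X\Big],\qquad
W'_Y:=\pi^\zeta\Big[\exp\Big(\beta\sum_{\substack{u\in O,\,v\in A'\\u\sim v}}\sigma_u\cdot\sigma_v\Big)\Bigm|Y\Big].
\]
The law of $(X,Y)$ under $\mu^\zeta_\Lambda$ is proportional to
\begin{equation}\label{eq:XY}
\mu^\fr_U[W_XW'_Y]\;\pi(\rd X)\,\pi^\zeta(\rd Y).
\end{equation}
Under $\pi(\cdot\mid X)$, the clusters that avoid $\Delta$ have fair independent signs, because $h^1=0$. If $X$ is good, every cluster adjacent to $A$ is of this kind, and averaging over its sign produces a hyperbolic cosine. Moreover, $\nabla_v\log W_X$ is an average of vectors of norm at most $4\beta$. Hence $W_X$ is admissible when $X$ is good. In the same way, $W'_Y$ is admissible when $Y$ is good.

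Now insert Proposition~\ref{prop:factor} into \eqref{eq:XY}. Conditionally on both variables being good, the law of $X$ has a density between $e^{-Cm^2\epsilon}$ and $e^{Cm^2\epsilon}$ with respect to the probability measure proportional to
\[
\ind\{X\text{ is good}\}\,e^{\kappa(W_X)}\,\pi(\rd X).
\]
This last measure does not depend on $\zeta$. Together with \eqref{eq:good}, this proves \eqref{eq:goal} and hence \eqref{eq:main}.

The remaining assertions follow after decreasing $c$. Gibbs measures exist by compactness, and each of them is, on $B_L$, a mixture of the measures $\mu^\zeta_{B_L}$. Letting $L\to\infty$ in \eqref{eq:main} gives (i). For (ii), condition on the spins outside $\{v:\dist(v,\Delta)<\dist(\Delta,\Delta')\}$ and apply \eqref{eq:main}. If $h=0$, then $\mu^{-\zeta}_{B_L}[\sigma_o]=-\mu^\zeta_{B_L}[\sigma_o]$, so \eqref{eq:main} with $\zeta'=-\zeta$ gives the first bound in (iii). The second follows from the first by conditioning on the spins outside $u+B_r$, where $r=\lfloor|u-v|_\infty/2\rfloor$.
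\end{proof}

\subsection{Proof of Proposition~\ref{prop:factor}}

Put $\Sigma:=\sum_{v\in A}\sigma^1_v$ and $\Sigma':=\sum_{v\in A'}\sigma^1_v$. Define
\[
f(s,t):=\mu^\fr_U\big[WW'e^{s\Sigma+t\Sigma'}\big]\quad(s,t\in\CC),\qquad F_{W,W'}(s,t):=\log f(s,t)\quad(s,t\in\R).
\]

\textsf{Step 1: the Lee--Yang property.}
The function $f$ is entire and positive on $\R^2$. Reversing all first coordinates shows that it is even. Up to a positive constant, $f(s,t)=Z(\bh+(s\ind_A+t\ind_{A'})e_1)$, with $Z$ as in Theorem~\ref{thm:LY2} and with real fields $\bh_v$ orthogonal to $e_1$. Adding $\eta e_1$ at every vertex, with $\eta>0$, puts the argument in $\cT^U$ for all $(s,t)\in\HH^2$. Letting $\eta\downarrow0$, Hurwitz's theorem shows that $f$ has no zero in $\HH^2$. By \eqref{eq:reflect}, also $|f(-\bar s,t)|\leq|f(s,t)|$ there.

\textsf{Step 2: approximate evenness.}
Fix $s,t>0$ and consider the probability measure proportional to $WW'e^{s\Sigma+t\Sigma'}\mu^\fr_U$. An open path from $A$ to $A'$ visits a vertex $x$ with $d(x)=2m+1$, and joins it to $x+S_{m-1}$. The box $x+B_{m-1}$ avoids $A\cup A'$, and it lies in $U$ together with its neighbors. The conditional law in this box is therefore of the form \eqref{eq:model}. By \eqref{eq:theta}, such a path exists with probability at most $\epsilon$.

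On the complementary event, reverse $\sigma^1$ on all clusters that meet $A$. This involution preserves $\rd\sigma$, the factors \eqref{eq:ES}, the field term, $W$, $W'$ and $\Sigma'$, and it sends $\Sigma$ to $-\Sigma$. Hence $f(-s,t)\geq(1-\epsilon)f(s,t)$, and Lemma~\ref{lem:schwarz} yields
\[
|\partial_s\partial_tF_{W,W'}(s,t)|\leq\frac{144\,\epsilon}{st}\qquad\text{for all }s,t>0.
\]
We integrate this over $[\theta,\lambda]^2$, where $\lambda:=\theta^{-2}$; note that $\log(\lambda/\theta)\leq3c_2m$. The first derivatives of $F_{W,W'}$ are bounded by $|\Lambda|$, so replacing $\theta$ by $0$ in the resulting four terms costs at most $4\epsilon$. We arrive at
\begin{equation}\label{eq:rectangle}
\big|F_{W,W'}(0,0)-F_{W,W'}(\lambda,0)-F_{W,W'}(0,\lambda)+F_{W,W'}(\lambda,\lambda)\big|\leq Cm^2\epsilon .
\end{equation}

\textsf{Step 3: pinning.}
Let $W(e_1)$ be the value of $W$ when all spins equal $e_1$. We claim that for every $t\geq0$,
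\begin{equation}\label{eq:pin}
\big|F_{W,W'}(\lambda,t)-F_{1,W'}(\lambda,t)-\log W(e_1)\big|\leq C\epsilon .
\end{equation}
The quantity inside the absolute value is $\log\nu[W/W(e_1)]$, where $\nu\propto W'e^{\lambda\Sigma+t\Sigma'}\mu^\fr_U$. For $v\in A$, the conditional law of $\sigma_v$ under $\nu$ given all other spins is within constant factors of the law with density proportional to $\exp(-\lambda|\sigma_v-e_1|_2^2/2)$. So the conditional mean of $|\sigma_v-e_1|_2$ is at most $C\lambda^{-1/2}=C\theta$, and that of $\exp(4\beta|\sigma_v-e_1|_2)$ is at most $1+C\theta$. By admissibility,
\[
|\log W-\log W(e_1)|\leq4\beta\sum_{v\in A}|\sigma_v-e_1|_2 .
\]
Integrating out one spin at a time gives $\nu[W/W(e_1)]\leq(1+C\theta)^{|A|}$, and Jensen's inequality gives $\nu[W/W(e_1)]\geq e^{-C\theta|A|}$. This proves \eqref{eq:pin}. The same bound holds with the two sides exchanged.

We apply these bounds to the last three terms of \eqref{eq:rectangle}. The numbers $\log W(e_1)$ and $\log W'(e_1)$ cancel, and the proposition follows with
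\begin{equation}\label{eq:kappa}
\kappa(W):=F_{W,1}(0,\lambda),\qquad\kappa'(W'):=F_{1,W'}(\lambda,0)-F_{1,1}(\lambda,\lambda).
\end{equation}
\qed

\section{Strong mixing and analyticity}\label{sec:analytic}

We derive Theorem~\ref{thm:analytic} from an estimate at a single scale. From now on a block means a $K$-block.

\begin{proposition}\label{prop:finite}
There exist $K\geq1$ and $\delta>0$ with the following property. Let $\Phi$ be real with $\|\Phi\|\leq\delta$, let $\Lambda$ be $K$-regular, and let $\zeta,\zeta'$ agree outside a block $Q\subset\Lambda^c$. Then
\[
\|\mu^{\zeta,\Phi}_\Lambda-\mu^{\zeta',\Phi}_\Lambda\|_{\{v\in\Lambda:\,\dist(v,Q)\geq K\}}\leq\tfrac1{32}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:analytic} assuming Proposition~\ref{prop:finite}]
For a block $Q\subset\Lambda^c$, let $D_Q:=\{v\in\Lambda:\dist(v,Q)\leq K\}$. This is a union of at most eight blocks. Every vertex adjacent to $\Lambda\setminus D_Q$ is at distance at least $K$ from $Q$.

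\textsf{Proof of (ii).}
Let $\alpha_n$ be the supremum of the left-hand side in (ii) over all $\Lambda,Q,\Delta,\zeta,\zeta'$ with $\dist(\Delta,Q)>nK$. Then $\alpha_0\leq1$. For $n\geq1$ we have $\Delta\subset\Lambda\setminus D_Q$. By Proposition~\ref{prop:finite}, we can couple the spins on $D_Q$ so that with probability at least $\frac{31}{32}$ the two configurations agree on the outer boundary of $\Lambda\setminus D_Q$. When they do not, we change the blocks of $D_Q$ one at a time; each is at distance more than $(n-1)K$ from $\Delta$. Thus $\alpha_n\leq\frac8{32}\alpha_{n-1}$, which gives the stated bound. Summing it over the blocks around a large square gives uniqueness.

\textsf{Proof of (i).}
Decrease $\delta$ so that $e^{32K^2\delta}-1\leq10^{-4}$. We show by induction on the number of blocks of $\Lambda$ that $\cZ_\Lambda$ never vanishes, and that
\begin{equation}\label{eq:induction}
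|\cZ_\Lambda(\zeta)/\cZ_\Lambda(\zeta')-1|\leq0.01\qquad\text{if $\zeta,\zeta'$ agree outside one block.}
\end{equation}
This is trivial for $\Lambda=\varnothing$. Let $D\subset\Lambda$ be a nonempty union of at most eight blocks, and let $\Lambda':=\Lambda\setminus D$. Let $\zeta_*$ extend $\zeta$ by the constant $e_1$ on $D$, and put
\[
R(\sigma_D):=\frac{\cZ_{\Lambda'}(\sigma_D,\zeta)}{\cZ_{\Lambda'}(\zeta_*)},\qquad\Psi:=\sum_{e\cap D\neq\varnothing,\ e\cap\Lambda'=\varnothing}\Phi_e .
\]
The induction hypothesis gives $|R-1|\leq1.01^8-1<0.09$, and we have $|\Psi|\leq32K^2\delta$. By the Markov property,
\begin{equation}\label{eq:recursion}
\frac{\cZ_\Lambda(\zeta)}{\cZ_{\Lambda'}(\zeta_*)}=\mu^\zeta_\Lambda[e^\Psi R],\qquad\big|\mu^\zeta_\Lambda[e^\Psi R]-\mu^\zeta_\Lambda[R]\big|\leq2\cdot10^{-4}.
\end{equation}
This ratio is within $0.1$ of $1$, so $\cZ_\Lambda(\zeta)\neq0$.

Now let $\zeta,\zeta'$ agree outside $Q$. If $D_Q=\varnothing$, then $\cZ_\Lambda(\zeta)=\cZ_\Lambda(\zeta')$. Otherwise take $D=D_Q$. The function $R$ and the number $\cZ_{\Lambda'}(\zeta_*)$ are then the same for $\zeta$ and $\zeta'$, and $R$ depends only on spins at distance $K$ from $Q$. Proposition~\ref{prop:finite} with zero perturbation gives $|\mu^\zeta_\Lambda[R]-\mu^{\zeta'}_\Lambda[R]|\leq2\cdot0.09/32<0.006$. By \eqref{eq:recursion}, the left-hand side of \eqref{eq:induction} is at most $0.0064/0.9<0.01$. This closes the induction.

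\textsf{Analyticity.}
For $(b,w)\in\CC\times\CC^\NN$ with $|b|+|w|_2<\min(\delta,\beta)$, take
\[
\Phi_{uv}:=b\,\sigma_u\cdot\sigma_v+\tfrac14w\cdot(\sigma_u+\sigma_v).
\]
Let $\Lambda_n\uparrow\Z^2$ be $K$-regular squares and let $\zeta\equiv e_1$. By (i), $\psi_n:=|\Lambda_n|^{-1}\log\cZ_{\Lambda_n}(\zeta)$ has a holomorphic branch on this convex domain with $\psi_n(0,0)=0$. As $\Re\psi_n\leq4\delta$, these functions form a normal family. At real points they converge to $\psi(\beta+b,h+w)-\psi(\beta,h)$. Any subsequential limit is therefore a holomorphic extension of this function.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:finite}}

We try to couple the two measures on many concentric contours around $Q$. Theorem~\ref{thm:main} handles the part of a contour that is away from $\Lambda^c$, and finite energy handles the rest. Let $K$ be large and set
\[
\delta:=K^{-3},\qquad\ell:=\lceil\log^2K\rceil,\qquad\ell':=\lceil\sqrt{\log K}\rceil .
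\]
We first note that for all finite $\Delta\subset V$ and all boundary conditions $\xi,\xi'$,
\begin{equation}\label{eq:half}
\|\mu^{\xi,\Phi}_V-\mu^{\xi',\Phi}_V\|_\Delta\leq\tfrac12\qquad\text{if}\quad
\begin{cases}|\Delta|\leq10K\text{ and }\dist(\Delta,V^c)>\ell,\text{ or}\\ |\Delta|\leq16\ell\text{ and }\dist(\Delta,V^c)>\ell'.\end{cases}
\end{equation}
Indeed, by the Markov property we may replace $V$ by the $\ell$- or $\ell'$-neighborhood of $\Delta$. The perturbation then changes densities by a factor $\exp(O(\delta K\ell^2))=1+o(1)$. In both cases the right-hand side of \eqref{eq:main} is $o(1)$ as $K\to\infty$.

For $0\leq j\leq n:=\lfloor K/(5\ell)\rfloor$, let $r_j:=\lceil K/4\rceil+2j\ell\in[K/4,3K/4]$ and
\[
\Gamma_j:=\{v\in\Lambda:\dist(v,Q)=r_j\},\qquad\Lambda_j:=\{v\in\Lambda:\dist(v,Q)>r_j\}.
\]
We claim that for $j<n$, the perturbed measures on $\Lambda_j$ with any two boundary conditions can be coupled to agree on $\Gamma_{j+1}$ with probability at least $p:=\frac14e^{-C\ell'}$.

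Let $\varrho(v)$ be the distance from $v$ to the complement of its own block. This function is $1$-Lipschitz, and $\dist(v,\Lambda_j^c)\geq\min(\varrho(v),2\ell)$ for $v\in\Gamma_{j+1}$. The square contour containing $\Gamma_{j+1}$ has at most $10K$ vertices. Its sides stay at distance at least $K/4$ from the block boundaries parallel to them, and it crosses block boundaries eight times. Hence the part of $\Gamma_{j+1}$ where $\varrho\leq\ell$ consists of at most $16$ segments, along each of which $\varrho$ takes the values $1,\dots,\ell$. We sample $\Gamma_{j+1}$ in three rounds.
\begin{enumerate}
\item On $\Gamma':=\Gamma_{j+1}\cap\{\varrho>\ell\}$, the first case of \eqref{eq:half} with $V=\Lambda_j$ gives agreement with probability at least $\frac12$.
\item On $\Gamma_{j+1}\cap\{\ell'<\varrho\leq\ell-\ell'\}$, the second case with $V=\Lambda_j\setminus\Gamma'$ gives agreement with conditional probability at least $\frac12$.
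\item At most $32\ell'$ vertices remain. By finite energy, they can be made to agree with conditional probability at least $e^{-C\ell'}$.
\end{enumerate}
This proves the claim.

We now couple $\mu^{\zeta,\Phi}_\Lambda$ and $\mu^{\zeta',\Phi}_\Lambda$ from $Q$ outwards, beginning with any coupling on $\Lambda\setminus\Lambda_0$. Suppose that both configurations have been sampled on $\Lambda\setminus\Lambda_j$. If they agree on $\Gamma_j$, they induce the same law on $\Lambda_j$, and we complete them identically. If not, and $j<n$, we use the claim on $\Gamma_{j+1}$ and then sample the rest of $\Lambda_j\setminus\Lambda_{j+1}$ from the two conditional laws. If they disagree on $\Gamma_n$, we complete them independently. The configurations differ somewhere on $\Lambda_n$ with probability at most $(1-p)^n$. Since $np=K^{1-o(1)}$, this is less than $\frac1{32}$ for large $K$. As $\Lambda_n$ contains every $v\in\Lambda$ with $\dist(v,Q)\geq K$, the proof is complete.
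\qed

\end{document}
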